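\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\lay}{\mathrm{lay}}
\newcommand{\inn}{\mathrm{in}}

\begin{document}

\title[Stable superflows past an impenetrable obstacle]{Stable Steady Superflows Past an Impenetrable Obstacle in the Whole Subsonic Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gross--Pitaevskii equation outside an impenetrable obstacle in two and three dimensions, when the healing length $\ve$ is small. Every subsonic potential Euler flow past the obstacle, however close to sonic, is shown to be the limit of steady vortex-free superflows that vanish on the wall. The velocity converges uniformly with rate $\ve$. These superflows are local minimizers of the energy and are nonlinearly stable. Conversely, a flow with a supersonic region is not a limit of stable superflows. This justifies the sonic criterion of Frisch, Pomeau and Rica for flows with a hydrodynamic limit. The proof minimizes a functional of the difference between the superflow and a corrected Euler flow. Its uniform convexity comes from a sharp inequality for the layer at the wall.
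\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the frictionless flow of a superfluid past a rigid body. In the frame of the body, the wave function solves the Gross--Pitaevskii equation
\begin{equation}\label{GPt}
i\ve\partial_t\Psi+\ve^2\Delta\Psi+(1-|\Psi|^2)\Psi=0\ \text{ in }\Omega,\qquad \Psi=0\ \text{ on }\partial\Omega .
\end{equation}
Here $\Omega\subset\R^n$, $n\in\{2,3\}$, is the exterior of the body, and $\ve>0$ is the ratio of the healing length to the size of the body. The boundary condition says that the body is impenetrable. Where a steady solution $\psi=fe^{i\varphi/\ve}$ does not vanish, it satisfies
\begin{equation}\label{Mad}
\ve^2\Delta f+(1-f^2-|\nabla\varphi|^2)f=0,\qquad \dv(f^2\nabla\varphi)=0 .
\end{equation}
Setting $\ve=0$ gives the equations of irrotational gas flow with adiabatic exponent $2$:
\begin{equation}\label{Euler}
\dv(\rho V)=0,\qquad V=\nabla\Phi,\qquad \rho=1-|V|^2 .
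\end{equation}
In these units the local Mach number is $|V|\sqrt{2/\rho}$, and \eqref{Euler} is elliptic exactly where it is less than $1$.

Subsonic flows past a body are classical. We refer to Shiffman \cite{Sh} and Bers \cite{Be} for the plane, and to Finn and Gilbarg \cite{FG} and Dong and Ou \cite{DO} for space. Li, Wang and Xiang \cite{LWX} obtained their low Mach number limit by minimizing a functional of the difference between the compressible and the incompressible flow.

For the superfluid, Frisch, Pomeau and Rica \cite{FPR} proposed the following criterion, on the basis of formal arguments and computations. Past a large obstacle there is a stable steady flow without vortices as long as the flow \eqref{Euler} is subsonic, and this flow breaks down when the sound speed is reached at some point. Huepe and Brachet \cite{HB} computed the stable and unstable branches for a disc. Pham, Nore and Brachet \cite{PNB} derived formal expansions of the boundary layers.

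There are few rigorous results. Mari\c{s} \cite{Ma1} treated a potential barrier in one dimension. Aftalion and Blanc \cite{AB} found vortex-free solutions at small speeds in a model for the edge of a trapped condensate. Lin and Zhang \cite{LZ} justified the time-dependent semiclassical limit in an exterior domain under the Neumann condition. The closest work is that of Lin and Wei \cite{LW}. For the Neumann condition, they constructed vortex-free solutions near subsonic flows, and in the plane also solutions with vortices. The Dirichlet condition is discussed there but is not covered by their theorems. To our knowledge, both the existence and the stability of the flow past an impenetrable body up to the sonic speed have remained open.

In this paper we prove both, and we show that the sonic threshold cannot be improved. The method is adapted from \cite{LWX}. We subtract the infinite energy of a reference flow, remove the linear term by means of the reference equations, and restrict the resulting functional to a set where it is convex uniformly in $\ve$. The estimate of the minimizer then shows that the restriction is inactive.

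The main difficulty is the wall. The second variation of the energy has a pointwise positive integrand only where $2|\nabla\varphi|^2<f^2$. In a layer of width $\ve$ the density $f^2$ falls to zero while the tangential velocity stays of order one. So this condition fails at every nonzero speed, and an unstable surface wave could appear before the outer flow is sonic. Surface waves at a flat wall do exist, and their spectrum was studied by Pikhitsa and Fischer \cite{PF}. We rule out the instability by adding an explicit null Lagrangian, which gives coercivity with the constant $1-M-O(\sqrt\ve)$, where $M$ is the largest Mach number of the Euler flow. Two further tools are borrowed. We factor out the reference solution as in Lassoued and Mironescu \cite{LM}, and we extract the phase from a regularization of the unknown, in the spirit of Mari\c{s} \cite{Ma2}.

Section 2 formulates the problems, states the main theorems and constructs the reference flow. Section 3 proves the inequality at the wall and solves the variational problem. Section 4 establishes the regularity of the minimizer and completes the proofs.

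\section{Obstacle Problem and the Semiclassical Limit}

Let $n\in\{2,3\}$. Let $\Omega$ be the connected exterior of a bounded open set with $C^\infty$ boundary $\Gamma$. Fix a tubular collar $\{\operatorname{dist}(x,\Gamma)<2d_0\}$. Let $d\in C^\infty(\overline\Omega)$ be equal to $\operatorname{dist}(x,\Gamma)$ in the collar, at least $d_0$ outside it, and constant near infinity. We use throughout
\[
D=\ve\nabla,\qquad d\mu=\ve^{-n}dx .
\]
Unless $dx$ is indicated, $L^p$ norms are taken with respect to $d\mu$. Constants do not depend on $\ve$.

\subsection{Obstacle problem for the Euler flow}\

\textbf{Problem 1.} Given $q_\infty\ge0$, find $\Phi\in C^2(\overline\Omega)$ solving \eqref{Euler}, with $\rho>0$, $V\cdot\nabla d=0$ on $\Gamma$, $V-q_\infty e_1\in L^2(dx)$, and
\begin{equation}\label{sub}
2|V|^2\le M^2\rho\quad\text{in }\Omega\quad\text{for some }M\in(0,1).
\end{equation}

By \cite{Sh,Be} for a plane profile and by \cite{DO} for $n=3$, there is a critical speed $\hat q>0$ such that Problem 1 is solvable for $q_\infty<\hat q$, and the largest Mach number of these flows ranges over $[0,1)$. We use this only to interpret the results.

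For a solution of Problem 1 we have $\rho\ge 2/3$, and $A=\rho I-2V\otimes V$ is uniformly positive definite. Each component of $V$ solves $\dv(A\nabla V_k)=0$. Standard elliptic estimates \cite{GT} therefore give $\Phi\in C^\infty(\overline\Omega)$ and $V-q_\infty e_1\in H^\infty:=\bigcap_kH^k(\Omega)$. We put
\begin{equation}\label{f0}
f_0=\sqrt\rho\,\tanh s,\qquad s=\sqrt{\rho/2}\;d/\ve .
\end{equation}

\subsection{Obstacle problem for the superflow and the main theorems}\

\textbf{Problem 2.} Find $\psi=fe^{i\varphi/\ve}$, with real $f,\varphi\in C^\infty(\overline\Omega)$ and $f>0$ in $\Omega$, such that
\begin{equation}\label{GP}
\ve^2\Delta\psi+(1-|\psi|^2)\psi=0\quad\text{in }\Omega,
\end{equation}
$\psi=0$ on $\Gamma$, and $(f^2,\nabla\varphi)\to(1-q_\infty^2,q_\infty e_1)$ as $|x|\to\infty$.

The energy density is $e(\Psi)=|D\Psi|^2+\frac12(1-|\Psi|^2)^2$. For a solution $\psi$ and $\Psi=\psi+u$ with $u\in H^1_0(\Omega)$, define
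\begin{align*}
\cE(\Psi)&=\int_\Omega\Big(|Du|^2-(1-|\psi|^2)|u|^2+\tfrac12(|\Psi|^2-|\psi|^2)^2\Big)d\mu,\\
\cN(\Psi)&=\int_\Omega\Big(|\psi|^2\,|D(\Psi/\psi)|^2+(|\Psi|^2-|\psi|^2)^2\Big)d\mu .
\end{align*}
If $u$ has compact support, then $\cE(\Psi)=\int(e(\Psi)-e(\psi))\,d\mu$ by \eqref{GP}. Thus $\cE$ is the relative energy, and it is the Hamiltonian of \eqref{GPt}. The quantity $\cN$ measures the distance from $\Psi$ to $\psi$, and it does not see a constant phase.

A solution of \eqref{GP} in an open set is called \emph{stable} if the quadratic part of $\cE$,
\[
\mathcal Q(u)=\int\Big(|Du|^2-(1-|\psi|^2)|u|^2+2(\re\bar\psi u)^2\Big)d\mu ,
\]
is nonnegative for all test functions $u$. Let $j=\im(\bar\psi D\psi)$ be the current. Equation \eqref{GP} gives $\dv j=0$ and $\frac12\ve^2\Delta|\psi|^2=|D\psi|^2-(1-|\psi|^2)|\psi|^2$. Integrating by parts, we obtain for real test functions $\sigma,\vt$
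\begin{equation}\label{second}
\mathcal Q\big(\psi(\sigma+i\vt)\big)=\int\Big(|\psi|^2(|D\sigma|^2+|D\vt|^2)+2|\psi|^4\sigma^2+4\sigma\, j\cdot D\vt\Big)d\mu .
\end{equation}

\begin{theorem}\label{main}
Let $\Phi$ solve Problem 1. There are $\ve_0,\delta>0$ and $C_0\ge1$ such that, for $0<\ve<\ve_0$, Problem 2 has a solution $\psi^\ve=f^\ve e^{i\varphi^\ve/\ve}$ with the following properties.
\begin{itemize}
\item[(i)] Everywhere in $\Omega$,
\[
|f^\ve/f_0-1|+|\nabla\varphi^\ve-\nabla\Phi|\le C_0\ve .
\]
\item[(ii)] The solution $\psi^\ve$ is stable. For every $\Psi\in\psi^\ve+H^1_0(\Omega)$ with $\cN(\Psi)\le\delta$,
\begin{equation}\label{well}
C_0^{-1}\cN(\Psi)\le\cE(\Psi)\le C_0\,\cN(\Psi).
\end{equation}
\item[(iii)] Let $\Psi_0\in\psi^\ve+H_0^1(\Omega)$ and $\cN(\Psi_0)\le\delta/(4C_0^2)$. Every solution $\Psi\in\psi^\ve+C([0,t_*);H^1_0)$ of \eqref{GPt} with $\Psi(0)=\Psi_0$ and $\cE(\Psi(t))\le\cE(\Psi_0)$ satisfies
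\begin{equation}\label{dyn}
\cN(\Psi(t))\le C_0^2\,\cN(\Psi_0)\quad\text{for all }t .
\end{equation}
Moreover, there is a global weak solution with datum $\Psi_0$ that satisfies \eqref{dyn}.
\end{itemize}
\end{theorem}

\begin{theorem}\label{conv}
Let $\ve_k\to0$, and let $\psi_k$ be smooth stable solutions of \eqref{GP} with $\ve=\ve_k$ in an open set $U$. Suppose that $|\psi_k|^2\to\rho$ in $L^2_{loc}(U,dx)$, and that the currents converge in distributions to $j\in L^1_{loc}(U,dx)$. Then $2|j|^2\le\rho^3$ almost everywhere. In particular, if $j=\rho V$, the Mach number of the limit is at most $1$ almost everywhere on $\{\rho>0\}$.
\end{theorem}

\begin{remark}
A potential flow past the obstacle is therefore a limit of stable superflows if it is uniformly subsonic, and only if it is nowhere supersonic. Theorem \ref{main} applies to every $q_\infty<\hat q$. No convexity, symmetry or smallness is assumed. The competitors $\Psi$ in \eqref{well} may have zeros.
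\end{remark}

\begin{remark}
We do not treat flows whose largest Mach number equals $1$. Theorem \ref{conv} is the rigorous form of Landau's long-wave argument. It does not exclude stable solutions whose densities keep oscillating as $\ve\to0$.
\end{remark}

\subsection{The reference flow}
For $\psi=fe^{i\varphi/\ve}$ and $v=\nabla\varphi$, the left side of \eqref{GP} is $(R_1+iR_2)e^{i\varphi/\ve}$, where
\[
R_1=\ve^2\Delta f+(1-f^2-|v|^2)f,\qquad R_2=2Df\cdot v+\ve f\dv v .
\]
Note that $fR_2=\ve\dv(f^2v)$.

\begin{proposition}\label{approx}
For small $\ve$ there are $f,\varphi\in C^\infty(\overline\Omega)$ with $f=0$ on $\Gamma$ and the limits at infinity of Problem 2, such that
\begin{equation}\label{adm}
|f/f_0-1|+|v-V|\le C\ve,\qquad |Df|\le C,
\end{equation}
and, for all $k\geq0$ and $i=1,2$,
\begin{equation}\label{res}
|D^kf|+|D^kv|\le C_k,\qquad \|D^kR_i\|_{L^\infty}+\|D^kR_i\|_{L^2(dx)}\le C_k\ve^4 .
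\end{equation}
Moreover, $\dv(f^2v)=R'+\dv G$. Here $G$ vanishes near $\Gamma$, the function $R'$ is supported in a fixed ball and has integral zero, and $\|R'\|_{L^2(dx)}+\|G\|_{L^2(dx)}\le C\ve^3$.
\end{proposition}

\begin{proof}
The proof has three steps.

\textbf{Step 1. Formal series.}
Use coordinates $(y,d)\in\Gamma\times[0,2d_0)$ in the collar, and put $z=d/\ve$. Let $\cS$ be the space of smooth functions on $\Gamma\times[0,\infty)$ that decrease rapidly in $z$ with all derivatives. We consider series $u=u^\out+u^\lay$ in powers of $\ve$. The coefficients of $u^\out$ are functions of $x$, and those of $u^\lay$ belong to $\cS$. The inner expansion $u^\inn$ is obtained by replacing each outer coefficient $U(y,\ve z)$ by its Taylor series in $\ve z$. Products of outer and layer terms are expanded in the same way. Such series can then be multiplied and differentiated by $D$.

We look for
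\[
f=\sum_{k\ge0}\ve^k(F_k+a_k),\qquad \varphi=\sum_{k\ge0}\ve^k\Phi_k+\sum_{k\ge2}\ve^kb_k,
\]
with $a_k,b_k\in\cS$, with $F_k,\nabla\Phi_k\in H^\infty$ for $k\ge1$, and with $f^\inn=0$ at $z=0$. The leading terms are $\Phi_0=\Phi$, $F_0=\sqrt\rho$ and $a_0=g-F_0|_\Gamma$, where
\[
g(y,z)=\sqrt{\rho(y)}\,\tanh\big(\sqrt{\rho(y)/2}\,z\big),\qquad g_{zz}+(\rho(y)-g^2)g=0 .
\]
The slip condition shows that $(\partial_d\varphi)^\inn$ has no term of order zero.

Let $\omega(y,d)\,dS\,dd$ be the volume element in the collar. Write
\[
\omega\dv(f^2\nabla\varphi)=\partial_dP+\dv_\Gamma\Pi,
\]
where $P=\omega f^2\partial_d\varphi$, and $\Pi$ consists of the $y$-components of $\omega f^2\nabla\varphi$. The second equation of \eqref{Mad} follows from
\begin{gather}
\dv(f^2\nabla\varphi)^\out=0,\qquad P^\out|_\Gamma=-\ve\dv_\Gamma\int_0^\infty\Pi^\lay dz,\label{outer}\\
P^\lay=\ve\dv_\Gamma\int_z^\infty\Pi^\lay dz' .\label{layer}
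\end{gather}
If \eqref{outer} holds up to some order, we may integrate its Taylor series in $d$. This shows that, up to the same order, \eqref{layer} is equivalent to
\begin{equation}\label{inner}
P^\inn=-\ve\dv_\Gamma\int_0^z\Pi^\inn dz' .
\end{equation}
The equations $R_1=0$, \eqref{outer} and \eqref{layer} hold at order zero.

\textbf{Step 2. Induction.}
Let $k\ge1$, and suppose that $F_l,a_l,\Phi_l,b_{l+1}$ are known for $l<k$. At order $k$, the equation $R_1^\out=0$ says that $F_0F_k+V\cdot\nabla\Phi_k$ is a known element of $H^\infty$. So the coefficient of $\ve^k$ in the outer flux is
\[
J_k=A\nabla\Phi_k+G_k,\qquad G_k\in H^\infty\text{ known}.
\]
By \eqref{outer} we must solve $\dv J_k=0$ with $J_k\cdot\nabla d$ prescribed on $\Gamma$. The boundary datum is a known tangential divergence, so its integral is zero. The Lax--Milgram theorem in $\{\nabla\eta\in L^2\}/\R$ and elliptic regularity give a solution with $\nabla\Phi_k\in H^\infty$. This also determines $F_k$.

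At order $k$, equation \eqref{layer} reads $g^2\partial_zb_{k+1}=r_k$ with $r_k\in\cS$ known. The coefficient $a_k$ does not occur, because $(\partial_d\varphi)^\inn$ has no term of order zero. In the equivalent form \eqref{inner}, every term of $r_k$ contains two coefficients of $f^\inn$ of order less than $k$, and these vanish at $z=0$. Hence $r_k=O(z^2)$ and $r_k/g^2\in\cS$. We set $b_{k+1}=-\int_z^\infty r_kg^{-2}dz'$.

Finally, $R_1^\lay=0$ at order $k$ and the wall condition say that
\[
-\partial_z^2a_k+(3g^2-\rho(y))a_k\ \text{ is a known element of }\cS,\qquad a_k|_{z=0}=-F_k|_\Gamma .
\]
Since $g>0$ solves $-g_{zz}+(g^2-\rho)g=0$, the quadratic form of this operator on $H^1_0(0,\infty)$ is at least $2\int g^2a^2dz$. Its potential tends exponentially to $2\rho(y)>0$. So the operator is invertible, depends smoothly on $y$, and gives a unique $a_k\in\cS$.

\textbf{Step 3. Truncation.}
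Keep $F_k,a_k,\Phi_k,b_{k+1}$ for $k\le3$. Put $z=d/\ve$, and multiply the layer terms by a fixed cut-off in $d$ that equals $1$ near $\Gamma$ and vanishes for $d\ge d_0$. Then $f=0$ on $\Gamma$.

The formal series of $R_1$ and $fR_2$ vanish modulo $\ve^4$. So does that of $R_2$, because $F_0>0$ and $g>0$ for $z>0$. Taylor's formula and the algebra property of $H^\infty$ give \eqref{res}. Also $|v-V|\le C\ve$. The function $f-f_0$ vanishes on $\Gamma$ and satisfies $|f-f_0|+|D(f-f_0)|\le C\ve$. This gives \eqref{adm}.

Let $J=\rho V+\sum_{k=1}^3\ve^kJ_k$. This field is divergence free and has zero total flux through $\Gamma$, hence through large spheres. Choose a fixed $\chi_1\in C_c^\infty(\R^n)$ equal to $1$ on the collar, and set
\[
G=(1-\chi_1)(f^2v-J),\qquad R'=\dv(f^2v-G).
\]
The field $f^2v-G$ vanishes on $\Gamma$ and equals $J$ outside the support of $\chi_1$. So $R'$ has bounded support and integral zero. The norm bounds follow from $\|G\|_{H^1(dx)}\le C\ve^4$ and \eqref{res}.
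\end{proof}

\section{Variational Approach to the Obstacle Problem}

In this section $\psi=fe^{i\varphi/\ve}$ is either the reference flow of Proposition \ref{approx}, or an exact solution of Problem 2 that satisfies \eqref{adm}. In the second case $R_1,R_2,R'$ and $G$ are zero. We assume that $\ve$ is small.

\subsection{Function spaces}
By \eqref{adm}, $f$ is comparable to $\min\{1,d/\ve\}$. Define the Hilbert spaces
\begin{gather*}
H=\Big\{u\in H^1_{loc}(\Omega):\ \|u\|_H^2=\int(f^2|Du|^2+|u|^2)\,d\mu<\infty\Big\},\\
\mathcal V=\{\vt\in H^1_{loc}(\Omega;\R):\ fD\vt\in L^2\}/\R .
\end{gather*}
Elements of $H$ are real or complex according to the context. On the normal lines to $\Gamma$ we have Hardy's inequality
\begin{equation}\label{hardy}
\int_0^\ve|u|^2dr\le C\int_0^{2\ve}r^2|u'|^2dr+C\int_\ve^{2\ve}|u|^2dr .
\end{equation}
By the usual Hardy inequality in $H^1_0$, the map $u\mapsto fu$ is an isomorphism of $H$ onto $H_0^1(\Omega)$. In particular $C_c^\infty(\Omega)$ is dense in $H$. From \eqref{hardy} and Sobolev's inequality,
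\begin{equation}\label{sob}
\|u\|_H^2\le C\int(f^2|Du|^2+f^4|u|^2)\,d\mu,\qquad \|fu\|_{L^p}\le C\|u\|_H\quad(2\le p\le6).
\end{equation}

Choose a maximal $\ve$-separated set $\{x_k\}$ in $\{d\ge\ve\}$. Let $\{\chi_k\}$ be a smooth partition of unity on $\overline\Omega$, with $\chi_k$ supported in $B_{3\ve}(x_k)$ and $|D\chi_k|\le C$. Let $\langle u\rangle_k$ be the mean of $u$ over $B_{\ve/2}(x_k)$, and put
\[
Su=\sum_k\langle u\rangle_k\,\chi_k .
\]
Then $S1=1$, and $S$ enlarges supports by at most $4\ve$. Poincar\'e's inequality and \eqref{hardy} give
\[
\int_{\Omega\cap B_{8\ve}(x_k)}|u-\langle u\rangle_k|^2d\mu\le C\int_{\Omega\cap B_{C\ve}(x_k)}f^2|Du|^2d\mu .
\]
Summing over $k$, we obtain
\begin{equation}\label{S}
\|DSu\|_{L^2\cap L^\infty}+\|u-Su\|_H\le C\|fDu\|_{L^2},\qquad \|Su\|_{L^\infty}+\|DSu\|_{L^\infty}\le C\|u\|_{L^2}.
\end{equation}

Next, let
\[
\ell(\vt)=\ve\int(R'\vt-G\cdot\nabla\vt)\,d\mu .
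\]
This functional vanishes on constants. It equals $\int fR_2\vt\,d\mu$ when $\vt\in H$ has bounded support. On a fixed large bounded part of $\Omega$, the Poincar\'e inequality holds with the weight $\min\{1,d\}\le Cf$ on the gradient. Therefore
\begin{equation}\label{ell}
|\ell(\vt)|\le C\ve^{3-n/2}\|fD\vt\|_{L^2}\le C\ve^{3/2}\|fD\vt\|_{L^2}.
\end{equation}

\subsection{Coercivity up to the sonic speed}
For real $\sigma\in H$ and $\vt\in\mathcal V$, define
\begin{gather*}
Q_0(\sigma,\vt)=\int f^2\big(|D\sigma|^2+|D\vt|^2+2f^2\sigma^2\big)d\mu,\\
Q(\sigma,\vt)=Q_0(\sigma,\vt)+4\int f^2\sigma\,v\cdot D\vt\,d\mu .
\end{gather*}
By \eqref{sob}, $Q_0$ is equivalent to $\|\sigma\|_H^2+\|fD\vt\|_{L^2}^2$. The next lemma is the central estimate of the paper.

\begin{lemma}\label{wall}
We have $|Q-Q_0|\le(M+C\sqrt\ve)\,Q_0$.
\end{lemma}

\begin{proof}
By \eqref{adm} and \eqref{sob}, replacing $(f,v)$ by $(f_0,V)$ changes $Q$ and $Q_0$ by $O(\ve)Q_0$. So we may assume $f=f_0$ and $v=V$. By density we may also assume $\sigma\in C_c^\infty(\Omega)$. The symbol $\mathcal R$ denotes any quantity bounded by $C\sqrt\ve\,Q_0$.

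\textbf{Step 1. Two profiles.}
For $s\ge0$ let
\[
T=\tanh s,\qquad Z=1+\frac{s(1-T^2)}{T},\qquad K=T-s(1-T^2).
\]
Then $1\le Z\le2$. The functions $Z-1$ and $1-K$ decay exponentially with their derivatives. We claim that
\begin{equation}\label{prof}
K'=2T^2(Z-1),\qquad -\tfrac12(T^2Z')'+2T^4Z=2T^2,\qquad 0\le K\le T^2Z .
\end{equation}

The first identity is $K'=2sT(1-T^2)$, and it gives $K\ge0$. For the second, let $L=-\frac12\partial_s^2+3T^2-1$. From $T''=-2T(1-T^2)$ we get $LT=2T^3$ and $LT'=0$, so $L(sT')=-T''$. Since $TZ=T+sT'$, it follows that $L(TZ)=2T$. The left side of the second identity equals $T\,L(TZ)$, which proves it. The last inequality follows from
\[
T^2Z-K=(1-T)\big(s(1+T)^2-T\big)\ge0 .
\]

From now on these functions are evaluated at the point $s$ of \eqref{f0}, so that $f^2=\rho T^2$. Write $\sigma=Z\tau$. By \eqref{sob},
\begin{equation}\label{tau}
\int\big(\tau^2+T^2|D\tau|^2+T^2|D\vt|^2\big)d\mu\le CQ_0 .
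\end{equation}
We have $Ds=\sqrt{\rho/2}\,\nabla d+O(\ve s)$, and $|\nabla d|=1$ in the collar. Hence
\[
D\cdot(f^2DZ)=\tfrac12\rho^2(T^2Z')'+O(\ve).
\]
An integration by parts and \eqref{prof} yield
\begin{equation}\label{gs}
\int f^2\big(|D\sigma|^2+2f^2\sigma^2\big)d\mu=\int\big(\rho T^2Z^2|D\tau|^2+2\rho^2T^2Z\tau^2\big)d\mu+\mathcal R .
\end{equation}

\textbf{Step 2. A null Lagrangian.}
Let $\nu=\chi(d/\sqrt\ve)\nabla d$, where $0\le\chi\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Then
\[
|\nu|\le1,\qquad |D\nu|\le C\sqrt\ve,\qquad |V\cdot\nu|\le C\sqrt\ve ,
\]
the last bound by the slip condition. Put $\kappa=\sqrt{\rho/2}\,K$, so that $0\le\kappa\le CT^2$. Where $\nu\ne\nabla d$ we have $s\ge c/\sqrt\ve$. Thus \eqref{prof} gives
\begin{equation}\label{Dk}
D\kappa=\rho T^2(Z-1)\nu+O(\ve)T^2,\qquad \nu\cdot D\kappa=\rho T^2(Z-1)+O(\ve)T^2 .
\end{equation}

The tensor $B_{lm}=\kappa\tau(V_l\nu_m-\nu_lV_m)$ is antisymmetric and has compact support in $\Omega$. Hence $\sum_{l,m}\int D_mB_{lm}\,D_l\vt\,d\mu=0$. By \eqref{Dk},
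\[
f^2\sigma V_l-\sum_mD_mB_{lm}=W_l+O(\sqrt\ve)\,T^2|\tau|,
\]
where
\[
W=\rho T^2\tau V-\kappa\big[(\nu\cdot D\tau)V-(V\cdot D\tau)\nu\big].
\]
Using \eqref{tau} and Young's inequality, we find
\begin{equation}\label{young}
4\Big|\int f^2\sigma V\cdot D\vt\,d\mu\Big|\le M\int f^2|D\vt|^2d\mu+\frac4M\int\frac{|W|^2}{\rho T^2}\,d\mu+\mathcal R .
\end{equation}

\textbf{Step 3. Estimate of $W$.}
The matrix $V\otimes\nu-\nu\otimes V$ has norm at most $|V|$. Expanding the square and using $|V\cdot\nu|\le C\sqrt\ve$, we get
\begin{gather*}
|W|^2\le|V|^2Y+C\sqrt\ve\,T^4|\tau||D\tau|,\\
Y:=\rho^2T^4\tau^2-2\rho T^2\kappa\,\tau\,\nu\cdot D\tau+\kappa^2|D\tau|^2 .
\end{gather*}
Since $|\nu|\le1$, we have $Y\ge0$. So \eqref{sub} gives
\begin{align*}
\frac4M\int\frac{|W|^2}{\rho T^2}\,d\mu
&\le M\int\Big(2\rho^2T^2\tau^2-2\rho\kappa\,\nu\cdot D(\tau^2)+\rho\frac{K^2}{T^2}|D\tau|^2\Big)d\mu+\mathcal R\\
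&=M\int\Big(2\rho^2T^2Z\tau^2+\rho\frac{K^2}{T^2}|D\tau|^2\Big)d\mu+\mathcal R .
\end{align*}
In the second line we integrated by parts and used \eqref{Dk}. By \eqref{prof}, $K^2/T^2\le T^2Z^2$. The lemma now follows from \eqref{gs} and \eqref{young}.
\end{proof}

\subsection{A variational formulation}
Write a competitor as $\Psi=\psi w$, and let $m=|w|^2-1$. If $w$ is changed only on a compact subset of $\Omega$, an integration by parts shows that $\int e(\Psi)\,d\mu$ changes by the same amount as the integral of
\begin{equation}\label{dens}
f^2|Dw|^2+\tfrac12f^4m^2-fR_1m+2f^2v\cdot\im(\bar wDw).
\end{equation}
The last term need not be integrable, so we remove its linear part.

Consider pairs $(\zeta,\theta)$, where $\zeta=\sigma+i\beta\in H$ and $\theta$ is real with $D\theta\in L^2\cap L^\infty$. Such a pair describes the function
\[
w=e^{i\theta}(1+\zeta).
\]
Put $\vt=\theta+\beta$. Then $m=2\sigma+|\zeta|^2$, and
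\begin{equation}\label{alg}
\begin{gathered}
e^{-i\theta}Dw=D\sigma+iD\vt+i\zeta D\theta,\\
\im(\bar wDw)-D\vt=mD\theta+\sigma D\beta-\beta D\sigma .
\end{gathered}
\end{equation}
We define the difference functional
\begin{align*}
I(\zeta,\theta)=\int\Big(&f^2|Dw|^2+\tfrac12f^4m^2-fR_1m\\
&+2f^2v\cdot\big(\im(\bar wDw)-D\vt\big)\Big)d\mu-2\ell(\vt).
\end{align*}

\begin{lemma}\label{exp}
The functional $I$ has the following properties.
\begin{itemize}
\item[(a)] If two pairs describe the same $w$ and agree outside a bounded set, they give the same value of $I$.
\item[(b)] If $\partial_\zeta I(\zeta,\theta)=0$, then $\psi w$ is a weak solution of \eqref{GP} with zero trace on $\Gamma$.
\item[(c)] We have
\begin{equation}\label{expand}
\begin{aligned}
I={}&Q(\sigma,\vt)-2\ell(\vt)-2\int fR_1\sigma\,d\mu\\
&+\int f\big(2R_2\sigma\beta-R_1|\zeta|^2\big)d\mu+I_3+I_4 .
\end{aligned}
\end{equation}
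Here $I_3$ and $I_4$ come from a trilinear and a quadrilinear form. Both forms are bounded, uniformly in $\ve$, for the norm $\|\zeta\|_H+\|D\theta\|_{L^2\cap L^\infty}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $h\in H$ is real and has bounded support, then
\[
\int f^2v\cdot Dh\,d\mu=-\int fR_2h\,d\mu=-\ell(h),
\]
by the density of $C_c^\infty(\Omega)$. Taking for $h$ the difference of the two functions $\vt$ gives (a). The same identity and \eqref{dens} show that a compactly supported variation of $\zeta$ changes $I$ and $\int e(\psi w)\,d\mu$ by the same amount. Since $f\zeta\in H^1_0$, this gives (b).

For (c), insert \eqref{alg} and use
\[
\int f^2v\cdot(\sigma D\beta-\beta D\sigma)\,d\mu=\int(2f^2\sigma\,v\cdot D\beta+fR_2\sigma\beta)\,d\mu .
\]
We obtain \eqref{expand} with
\begin{align*}
I_3&=2\int\Big(f^2\re\big[(D\sigma-iD\vt)\cdot i\zeta D\theta\big]+f^4\sigma|\zeta|^2+f^2|\zeta|^2v\cdot D\theta\Big)d\mu,\\
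I_4&=\int\Big(f^2|\zeta|^2|D\theta|^2+\tfrac12f^4|\zeta|^4\Big)d\mu .
\end{align*}
The bounds follow from \eqref{sob} and H\"older's inequality.
\end{proof}

Many pairs describe the same $w$. We remove this freedom with the operator $S$. Let $X$ be the Hilbert space of real pairs $(\sigma,\vt)\in H\times\mathcal V$, with norm $\|(\sigma,\vt)\|_X^2=\|\sigma\|_H^2+\|fD\vt\|^2_{L^2}$. Set
\begin{equation}\label{chart}
\theta=S\vt,\qquad \zeta=\sigma+i(\vt-S\vt),\qquad \mathcal I(\sigma,\vt)=I(\zeta,\theta).
\end{equation}

\textbf{Problem 3.} Let $\psi$ be the reference flow. For a small $r>0$, minimize $\mathcal I$ over the ball $\|(\sigma,\vt)\|_X\le r$.

\subsection{Existence and uniqueness of the minimizer}

\begin{theorem}\label{min}
There is $r>0$, independent of $\ve$, such that for small $\ve$ Problem 3 has a unique minimizer. It satisfies
\begin{equation}\label{small}
\|\zeta\|_H+\|D\theta\|_{L^2\cap L^\infty}\le C\ve^{3/2},
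\end{equation}
and $\psi^\ve=\psi e^{i\theta}(1+\zeta)$ is a weak solution of \eqref{GP} with zero trace on $\Gamma$.
\end{theorem}

\begin{proof}
\textbf{Step 1. Uniform convexity.}
By \eqref{S} and Lemma \ref{exp}(c), $\mathcal I$ is a continuous polynomial of degree at most four on $X$, and its coefficients are bounded uniformly in $\ve$. By \eqref{res}, its quadratic part differs from $Q$ by a form of norm $O(\ve^4)$. Lemma \ref{wall} gives $Q\ge\frac12(1-M)Q_0$. So there are $r,c>0$, independent of $\ve$, such that the second derivative of $\mathcal I$ is at least $2c$ on the ball of radius $r$. A continuous uniformly convex function on a closed ball of a Hilbert space has a unique minimizer.

\textbf{Step 2. Removal of the constraint.}
By \eqref{res} and \eqref{ell}, the linear part of $\mathcal I$ has norm at most $C\ve^{3/2}$. At the minimizer,
\[
0=\mathcal I(0,0)\ge\mathcal I(\sigma,\vt)\ge c\|(\sigma,\vt)\|_X^2-C\ve^{3/2}\|(\sigma,\vt)\|_X .
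\]
With \eqref{S}, this proves \eqref{small}. For small $\ve$ the minimizer lies in the interior of the ball, so it is a critical point of $\mathcal I$.

\textbf{Step 3. The equation.}
Let $\xi=\xi_1+i\xi_2\in C_c^\infty(\Omega)$, and consider $(\sigma+\lambda\xi_1,\vt+\lambda\xi_2)$ for real $\lambda$. By Lemma \ref{exp}(a), the value of $\mathcal I$ there is $I(\zeta_\lambda,\theta)$, where
\[
1+\zeta_\lambda=e^{i\lambda S\xi_2}\big(1+\zeta+\lambda(\xi-iS\xi_2)\big).
\]
Differentiating at $\lambda=0$ gives
\[
\partial_\zeta I(\zeta,\theta)\,[\,\xi+i\zeta S\xi_2\,]=0 .
\]
By \eqref{S}, $\|\zeta S\xi_2\|_H\le C\|\zeta\|_H\|\xi\|_H$. So this identity extends to all $\xi\in H$, and by \eqref{small} the map $\xi\mapsto\xi+i\zeta S\xi_2$ is invertible on $H$. Hence $\partial_\zeta I=0$, and Lemma \ref{exp}(b) applies.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{conv}}

\subsection{Regularity of the minimizer}

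\begin{lemma}\label{reg}
For small $\ve$, the function $\psi^\ve$ of Theorem \ref{min} solves Problem 2. The pair $(f^\ve,\nabla\varphi^\ve)$ satisfies \eqref{adm}.
\end{lemma}

\begin{proof}
Fix $x_0\in\overline\Omega$, and let $h=e^{-i\theta(x_0)}\psi^\ve-\psi$ on $\Omega\cap B_{4\ve}(x_0)$. Use the variable $(x-x_0)/\ve$. In this variable the boundary is uniformly smooth, and $\psi$ is bounded with all its derivatives. By \eqref{small}, the $H^1$ norm of $h$ is at most $C\ve^{3/2}$. The function $h$ vanishes on $\Gamma$ and solves
\[
\ve^2\Delta h=(1-|\psi|^2)\psi-(1-|\psi+h|^2)(\psi+h)-(R_1+iR_2)e^{i\varphi/\ve}.
\]
The right side is bounded by $C(|h|+|h|^3+\ve^4)$. Since $n\le3$, it is $O(\ve^{3/2})$ in $L^2$. The $H^2$ estimate, the embedding $H^2\subset C^{1/2}$ and the Schauder estimates \cite{GT} give
\[
|D^kh|\le C_k\ve^{3/2}\quad\text{on }\Omega\cap B_{2\ve}(x_0),\qquad k\ge0 .
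\]

Near $\Gamma$, the quotient $\psi/(d/\ve)$ has bounded derivatives in the stretched variable, and its modulus is bounded below. Since $h=0$ on $\Gamma$, the quotient $h/\psi$ is smooth up to $\Gamma$ and obeys the same bounds on $\Omega\cap B_\ve(x_0)$. At the point $x_0$ we have $h/\psi=\zeta$. Thus $w=\psi^\ve/\psi$ is smooth on $\overline\Omega$, and
\[
|\zeta|+|Dw|\le C\ve^{3/2}\quad\text{in }\Omega .
\]
So $w$ has no zeros. We set $f^\ve=f|w|$ and $\varphi^\ve=\varphi+\ve\big(\theta+\arg(1+\zeta)\big)$. Then $\nabla\varphi^\ve=v+\im(Dw/w)$, and \eqref{adm} follows.

For fixed $\ve$, the local norms of $\zeta$, $D\theta$, $R_1$ and $R_2$ used above tend to zero as $|x_0|\to\infty$. Hence $|w|\to1$ and $Dw\to0$ at infinity, which gives the limits required in Problem 2.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Existence and part (i) follow from Lemma \ref{reg}. From now on we apply Section 3 to the exact solution $\psi=\psi^\ve$, with $f=f^\ve$. By \eqref{second} and Lemma \ref{wall}, $\psi^\ve$ is stable. The remaining assertions are proved in three steps.

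\textbf{Step 1. Decomposition of a competitor.}
Let $\Psi=\psi w$ with $w-1\in H$, so that
\[
\cN=\int\big(f^2|Dw|^2+f^4m^2\big)d\mu .
\]
Both $\cE$ and $\cN$ are continuous functions of $w-1\in H$. It therefore suffices to prove \eqref{well} when $w-1\in C_c^\infty(\Omega)$ and $\cN\le2\delta$. In that case $\cE(\Psi)=I(w-1,0)$ by \eqref{dens}.

Since $\big||w|-1\big|\le|m|$, the bound \eqref{sob} gives $\||w|-1\|_H\le C\cN^{1/2}$. With \eqref{S}, we get
\[
\|w-Sw\|_H+\|DSw\|_{L^2\cap L^\infty}+\||Sw|-1\|_{L^2}\le C\cN^{1/2}.
\]
The last two bounds imply $\||Sw|-1\|_{L^\infty}\le C\cN^{1/2}$. Thus $|Sw|\ge\frac12$ if $\delta$ is small.

The one-form $a=\im(\nabla Sw/Sw)$ is closed, and its periods lie in $2\pi\mathbb Z$. It satisfies
\[
\|a\|^2_{L^2(dx)}\le C\ve^{n-2}\cN\le C\delta .
\]
Fix finitely many loops that generate the first homology group of $\Omega$. Averaging over small translates of a loop bounds its period by $C\|a\|_{L^2(dx)}$. So all periods vanish if $\delta$ is small, and $Sw=|Sw|e^{i\theta}$ with $\theta$ single valued. As $Sw=1$ near infinity, we may take $\theta=0$ there. Put
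\[
\zeta=we^{-i\theta}-1=(w-Sw)e^{-i\theta}+|Sw|-1 .
\]
Then $\zeta$ has bounded support, and
\begin{equation}\label{dec}
\|\zeta\|_H+\|D\theta\|_{L^2\cap L^\infty}\le C\cN^{1/2}.
\end{equation}

\textbf{Step 2. Proof of \eqref{well}.}
By Lemma \ref{exp}(a), $\cE(\Psi)=I(\zeta,\theta)$. The residuals are now zero, so \eqref{expand} and \eqref{dec} give
\[
\cE(\Psi)=Q(\sigma,\vt)+O(\cN^{3/2}).
\]
In the same way, \eqref{alg} gives
\[
\cN=\int f^2\big(|D\sigma|^2+|D\vt|^2+4f^2\sigma^2\big)d\mu+O(\cN^{3/2}).
\]
The last integral lies between $Q_0$ and $2Q_0$. By Lemma \ref{wall}, $\frac12(1-M)Q_0\le Q\le2Q_0$. Taking $\delta$ small, independently of $\ve$, proves \eqref{well}.

\textbf{Step 3. Proof of (iii).}
The function $t\mapsto\cN(\Psi(t))$ is continuous. As long as it is at most $\delta$, the inequalities \eqref{well} give
\[
\cN(\Psi(t))\le C_0\cE(\Psi(t))\le C_0\cE(\Psi_0)\le C_0^2\cN(\Psi_0)\le\delta/4 .
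\]
So it never reaches $\delta$, and \eqref{dyn} holds.

To construct a global solution, write \eqref{GPt} for $u=\Psi-\psi$ as
\[
i\ve\partial_tu=-\ve^2\Delta u-(1-|\psi|^2)u+(|\Psi|^2-|\psi|^2)\Psi .
\]
Apply the Galerkin method in increasing finite-dimensional complex subspaces of $C_c^\infty(\Omega)$ whose union is dense in $H^1_0$. Choose initial data that converge to $\Psi_0-\psi$ in $H_0^1$. The approximations conserve $\cE$, so the argument above bounds their $\cN$. Testing with $u$ and taking imaginary parts gives
\[
\ve\frac{d}{dt}\|u\|^2_{L^2}\le C\cN^{1/2}\|u\|_{L^2}.
\]
Also $\|Du\|_{L^2}^2\le\cE+C\|u\|_{L^2}^2$. Thus the approximations are global, and they are bounded in $H_0^1$ on bounded time intervals. By the usual compactness argument, a subsequence converges weakly in $H^1_0$ at each time to a weak solution. Since $\cN$ is weakly lower semicontinuous, this solution satisfies \eqref{dyn}. \qed

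\subsection{Proof of Theorem \ref{conv}}
The identity \eqref{second} holds for every smooth solution, with or without zeros. Fix a real $\eta\in C_c^\infty(U)$, a vector $\xi\in\R^n$ and a number $b\in\R$. Apply \eqref{second} to $\psi_k$ with
\[
\sigma=\eta\cos(\xi\cdot x/\ve_k+\alpha),\qquad \vt=-b\,\eta\sin(\xi\cdot x/\ve_k+\alpha).
\]
Add the two inequalities obtained for $\alpha=0$ and $\alpha=\pi/2$. The oscillating terms cancel exactly, and we get
\[
\int\Big((1+b^2)|\psi_k|^2\big(\eta^2|\xi|^2+\ve_k^2|\nabla\eta|^2\big)+2|\psi_k|^4\eta^2-4b\,\eta^2j_k\cdot\xi\Big)dx\ge0,
\]
where $j_k$ is the current of $\psi_k$. Let $k\to\infty$. Since $\eta$ is arbitrary, at almost every point
\[
(1+b^2)\rho|\xi|^2+2\rho^2-4b\,j\cdot\xi\ge0 .
\]
This holds first for rational $b$ and $\xi$, and then for all $b$ and $\xi$ by continuity. Put $\xi=p/b$ and let $b\to\infty$. We obtain
\[
\rho|p|^2+2\rho^2-4j\cdot p\ge0\qquad\text{for all }p\in\R^n .
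\]
If $\rho=0$, this forces $j=0$. If $\rho>0$, the choice $p=2j/\rho$ gives $2|j|^2\le\rho^3$. \qed

\begin{thebibliography}{99}

\bibitem{AB} A. Aftalion and X. Blanc, Existence of vortex-free solutions in the Painlev\'e boundary layer of a Bose--Einstein condensate, \textit{J. Math. Pures Appl.} \textbf{83} (2004) 765--801.

\bibitem{Be} L. Bers, Existence and uniqueness of a subsonic flow past a given profile, \textit{Comm. Pure Appl. Math.} \textbf{7} (1954) 441--504.

\bibitem{DO} G.-C. Dong and B. Ou, Subsonic flows around a body in space, \textit{Comm. Partial Differential Equations} \textbf{18} (1993) 355--379.

\bibitem{FG} R. Finn and D. Gilbarg, Three-dimensional subsonic flows, and asymptotic estimates for elliptic partial differential equations, \textit{Acta Math.} \textbf{98} (1957) 265--296.

\bibitem{FPR} T. Frisch, Y. Pomeau and S. Rica, Transition to dissipation in a model of superflow, \textit{Phys. Rev. Lett.} \textbf{69} (1992) 1644--1647.

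\bibitem{GT} D. Gilbarg and N. Trudinger, \textit{Elliptic Partial Differential Equations of Second Order}, second edition, Springer, 1983.

\bibitem{HB} C. Huepe and M.-E. Brachet, Scaling laws for vortical nucleation solutions in a model of superflow, \textit{Physica D} \textbf{140} (2000) 126--140.

\bibitem{LM} L. Lassoued and P. Mironescu, Ginzburg--Landau type energy with discontinuous constraint, \textit{J. Anal. Math.} \textbf{77} (1999) 1--26.

\bibitem{LWX} M. Li, T.-Y. Wang and W. Xiang, Low Mach number limit of multidimensional steady flows on the airfoil problem, arXiv:1901.04320 (2019).

\bibitem{LW} F.-H. Lin and J. Wei, Superfluids passing an obstacle and vortex nucleation, \textit{Discrete Contin. Dyn. Syst.} \textbf{39} (2019) 6801--6824.

\bibitem{LZ} F.-H. Lin and P. Zhang, Semiclassical limit of the Gross--Pitaevskii equation in an exterior domain, \textit{Arch. Ration. Mech. Anal.} \textbf{179} (2006) 79--107.

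\bibitem{Ma1} M. Mari\c{s}, Stationary solutions to a nonlinear Schr\"odinger equation with potential in one dimension, \textit{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{133} (2003) 409--437.

\bibitem{Ma2} M. Mari\c{s}, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, \textit{Ann. of Math.} \textbf{178} (2013) 107--182.

\bibitem{PNB} C.-T. Pham, C. Nore and M.-E. Brachet, Boundary layers and emitted excitations in nonlinear Schr\"odinger superflow past a disk, \textit{Physica D} \textbf{210} (2005) 203--226.

\bibitem{PF} P. V. Pikhitsa and U. R. Fischer, Exact surface-wave spectrum of a dilute quantum liquid, \textit{Phys. Rev. B} \textbf{99} (2019) 184504.

\bibitem{Sh} M. Shiffman, On the existence of subsonic flows of a compressible fluid, \textit{J. Rational Mech. Anal.} \textbf{1} (1952) 605--652.

\end{thebibliography}
\end{document}
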